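\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\hBox}{\widehat{\Box}}
\newcommand{\dive}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
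\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\title[Stationary perturbations of Kerr without axisymmetry]{Energy boundedness and growing modes for the wave equation in stationary perturbations of Kerr without axisymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scalar waves are known to have uniformly bounded energy on stationary, axisymmetric spacetimes which are $C^1$-close to a subextremal Kerr black hole. We show that the need for axisymmetry depends on the spin. For $|a|\le M/2$, we prove uniform boundedness, with no loss of derivatives, on every stationary short-range $C^1$-small perturbation of Kerr. No second symmetry and no Killing horizon are assumed, and stable trapping is allowed. For $M/\sqrt2\le|a|<M$, we construct smooth stationary perturbations, compactly supported in space and arbitrarily small in $C^{1,\alpha}$ for any $\alpha<1$, which carry exponentially growing modes. The boundedness proof follows a scheme of Ma and Szeftel, in which a conditional microlocal estimate is closed by treating the perturbation as a source term in Kerr. To it we add a Carleman estimate across the trapping region.
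\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The boundedness problem}

\subsubsection{Kerr spacetimes}

Let $|a|<M$, and set $\De=r^2-2Mr+a^2$ and $|q|^2=r^2+a^2\cos^2\theta$. In Boyer--Lindquist coordinates, the Kerr metric $g_0$ of mass $M$ and specific angular momentum $a$ is determined by
\begin{equation}\label{eq:kerr}
\begin{gathered}
|q|^2g_0^{-1}(\xi,\xi)=\De\xi_r^2-\frac{K^2}{\De}+\Theta,\\
K=(r^2+a^2)\xi_t+a\xi_\phi,\qquad \Theta=\xi_\theta^2+\Big(a\sin\theta\,\xi_t+\frac{\xi_\phi}{\sin\theta}\Big)^2 .
\end{gathered}
\end{equation}
It extends smoothly across the event horizon $r=r_+:=M+\sqrt{M^2-a^2}$. It is stationary and axisymmetric, with Killing fields $\pr_t$ and $\pr_\phi$.

\subsubsection{Superradiance and trapping}

The most basic stability property of the wave equation
\begin{equation}\label{eq:wave}
\Box_g\psi=0
\end{equation}
is that the energy at any later time is bounded by a fixed multiple of the initial energy. Two features of Kerr make this hard to prove.
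\begin{itemize}
\item \emph{Superradiance.} For $a\neq0$, the field $\pr_t$ is spacelike in the ergoregion, which lies in $\{r\le 2M\}$. The conserved energy has no sign there, and waves can draw energy from the black hole.
\item \emph{Trapping.} Some null geodesics neither cross the horizon nor escape. Their radii fill an interval $[r_1,r_2]$, and $r_1>2M$ exactly when $|a|<M/\sqrt2$.
\end{itemize}
In Kerr, trapped geodesics are unstable, so waves disperse before superradiance can build up. This instability involves second derivatives of the metric. A perturbation which is small only in $C^1$ can create stable trapping, and then integrated local energy decay fails with any finite loss of derivatives. Boundedness may still survive, which leads to the following question.

\begin{question}\label{q:main}
Let $g$ be stationary and sufficiently close in $C^1$ to a subextremal Kerr metric. Is the energy of solutions to \eqref{eq:wave} uniformly bounded?
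\end{question}

\subsection{State of the art on energy boundedness}

\subsubsection{Exact Kerr}

Boundedness on Schwarzschild goes back to Kay--Wald \cite{KW}. Mode stability on Kerr is due to Whiting \cite{Wh} and, on the real axis, to Shlapentokh-Rothman \cite{SR15}. For $|a|\ll M$, boundedness was proved by Dafermos--Rodnianski \cite{DR11}, and integrated decay by Dafermos--Rodnianski \cite{DR10}, Tataru--Tohaneanu \cite{TT} and Andersson--Blue \cite{AB}. Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRSR} obtained both for all $|a|<M$. See He--Klainerman \cite{HK} for a recent approach in physical space.

\subsubsection{Perturbations which do not create stable trapping}

Ma--Szeftel \cite{MS} proved energy-Morawetz estimates for $|a|<M$ on metrics which converge to Kerr, together with two derivatives, at an integrable rate in time. Quasilinear equations in that range are treated in \cite{DHRT}, and proofs of the nonlinear stability of subextremal Kerr have been given by Hintz \cite{Hi} and Szeftel \cite{Sz}. For stationary perturbations which are small in $C^k$ with $k$ large, trapping stays normally hyperbolic, and the high frequency theory of Wunsch--Zworski \cite{WZ} and Dyatlov \cite{Dy} applies.

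\subsubsection{Perturbations which are small in $C^1$}

The theorem of \cite{DR11} answers Question \ref{q:main} positively for \emph{axisymmetric} metrics near Schwarzschild whose horizon generator lies in the span of the two Killing fields. Shlapentokh-Rothman--Tohaneanu \cite{ST} reached the whole range $|a|<M$, again for \emph{axisymmetric} metrics. These are the results closest to ours. Axisymmetry provides a projection onto superradiant frequencies which commutes with $\Box_g$. We know of no earlier answer to Question \ref{q:main} without this symmetry, even for $a=0$. In Moschidis' theorem on logarithmic decay for general stationary spacetimes \cite{Mo16}, boundedness is a hypothesis.

\subsubsection{Superradiant instabilities}

Shlapentokh-Rothman \cite{SR14} constructed growing modes for the Klein--Gordon equation on Kerr. Moschidis \cite{Mo17} constructed them for short-range potentials and for deformations of the metric. Those examples are axisymmetric and do not address $C^1$-small perturbations of a fixed subextremal Kerr metric.

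\subsection{First version of the main results}

The answer to Question \ref{q:main} depends on the spin. Precise statements are given in Theorems \ref{thm:bdd} and \ref{thm:grow}.

\begin{theorem}[Boundedness, rough version]\label{thm:bdd0}
Let $|a|\le M/2$. On every stationary metric which is close to $g_0$ in a weighted $C^1$ norm, solutions to \eqref{eq:wave} satisfy
\[
\sup_{t\ge0}\E[\psi](t)+\int_0^\infty\!\!\int_{r\le 2M}|\pr\psi|^2\les \E[\psi](0),
\]
where $\E$ is the nondegenerate energy.
\end{theorem}

\begin{theorem}[Growing modes, rough version]\label{thm:grow0}
Let $M/\sqrt2\le|a|<M$. There are smooth stationary metrics, arbitrarily close to $g_0$ in $C^1$ and equal to it outside an arbitrarily thin shell around $r=r_1$, on which \eqref{eq:wave} has a smooth, finite energy, exponentially growing solution.
\end{theorem}

\begin{remark}[Role of axisymmetry]
Theorem \ref{thm:bdd0} removes axisymmetry and the Killing horizon from the setting of \cite{DR11}, for short-range perturbations, and covers an explicit range of spins. Theorem \ref{thm:grow0} shows that axisymmetry cannot be removed from the theorem of \cite{ST}. As a statement about all $|a|<M$, Question \ref{q:main} therefore has a negative answer.
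\end{remark}

\begin{remark}[The remaining range]
We do not decide the case $M/2<|a|<M/\sqrt2$, and we do not claim that either endpoint is sharp.
\end{remark}

\subsection{Strategy of the proofs}

\subsubsection{The scheme of Ma and Szeftel}

The architecture of the proof of Theorem \ref{thm:bdd0} comes from \cite{MS}, and has three parts.
\begin{enumerate}
\item Pass to a problem on the whole time axis. This allows multipliers which are differential in $r$ and nonlocal along the level sets of $r$.
\item Prove a microlocal estimate on the perturbed metric, conditional on lower order terms.
\item Recover those terms by viewing $(\Box_g-\Box_{g_0})\psi$ as a source and using \cite{DRSR} as a black box.
\end{enumerate}
Under stable trapping, the lower order terms are not bounded by the initial energy in the trapping region. We therefore carry out (2) only in a region $r\le R_3$, with $2M<R_3<r_1$, and (3) only for bounded time frequencies. In (2), the solution is controlled by the \emph{signed} flux of the $\pr_t$-energy through a shell surrounding the ergoregion. This flux is bounded by conservation of energy, so no projection onto superradiant frequencies is needed. To keep to one derivative of the metric, we argue with defect measures \cite{Ge,Ta}, in the manner of Burq \cite{Bu02}.

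\subsubsection{Crossing the trapping region}

At high time frequency, the errors in (2) live on a larger set than the one being controlled. We close this gap with radial multipliers conjugated by $e^{|D_t|\Phi_\pm(r)}$. Carleman weights which become constant are due to Burq \cite{Bu98} and Cardoso--Vodev \cite{CV}, and our computation is close to that of Datchev \cite{Da}. The new point is the construction of two overlapping weights whose maximum is attained on a whole neighborhood of the ergoregion. This reduces to comparing two tunnelling integrals, for a prograde and a retrograde light ray, and is where $|a|\le M/2$ is used.

\subsubsection{Construction of growing modes}

For Theorem \ref{thm:grow0}, we first dig a small axisymmetric potential well next to the prograde photon orbit. It holds a wave which loses energy exponentially slowly. When $|a|\ge M/\sqrt2$, the well meets the ergoregion. A wave with the same time frequency, a larger azimuthal number and negative energy can then travel from the well to the horizon. We add a tiny multiple of this second wave, large enough to outweigh the loss, and solve for a metric on which the sum is an exact mode. Prescribing the solution before the coefficients is classical in counterexamples to unique continuation \cite[Section 13.6]{Ho}. Reaching a growing mode from a real one follows \cite{SR14,Mo17}.

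\subsection{Structure of the rest of the paper}

Sections \ref{sec:prelim} and \ref{sec:basic} contain the setting and the standard estimates. In Section \ref{sec:main} we state both theorems and deduce boundedness from a global estimate in frequency space. Section \ref{sec:global} reduces that estimate to three propositions, which are proved in Sections \ref{sec:near}--\ref{sec:low}. Section \ref{sec:grow} constructs the growing modes and is independent of Sections \ref{sec:global}--\ref{sec:low}.

\section{Preliminaries}\label{sec:prelim}

By scaling and reflection, we take $M=1$ and $0\le a<1$ from now on.

\subsection{Regular coordinates}

Let $0\le\chi_0(r)\le1$ be smooth, equal to $1$ for $r\le3$ and to $0$ for $r\ge4$. Define $(t,\phi)$ to agree with the Boyer--Lindquist coordinates for $r\geq4$ and to satisfy
\[
dt=dt_{BL}+\chi_0\frac{2r}{\De}dr,\qquad d\phi=d\phi_{BL}+\chi_0\frac a\De dr .
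\]
In these coordinates $g_0$ is smooth across $r=r_+$, and $dt$ is timelike. Let $x\in\R^3$ have polar coordinates $(r,\theta,\phi)$. Fix $r_0<r_+$ close to $r_+$, and put
\[
\Sigma=\{x: r\ge r_0\},\qquad \MM=\R_t\times\Sigma .
\]
Components, derivatives $\pr$ and norms $|\cdot|$ refer to the Cartesian coordinates $(t,x)$. Functions in $C_c^\infty(\Sigma)$ need not vanish at $r=r_0$.

\subsection{Null geodesics of Kerr}

Define
\begin{equation}\label{eq:ys}
s_\pm(r,y)=y^2-\frac{(r^2\pm ay)^2}{\De},\qquad y_\pm(r)=\frac{r^2}{\sqrt\De\mp a},
\end{equation}
where $y_-$ is considered for $r>r_+$ and $y_+$ for $r>2$. Then $s_\pm(r,y_\pm(r))=0$. For $r>2$ we have $\De>a^2$, so $s_\pm$ is a convex quadratic in $y$ which is negative at $y=0$. Hence
\begin{equation}\label{eq:smono}
\pr_ys_\pm(r,y)>0\qquad\text{for } r>2,\ y\ge y_\pm(r).
\end{equation}

\begin{lemma}\label{lem:y}
Let $r_1\le3\le r_2$ be the roots in $(1,\infty)$ of $r(r-3)^2=4a^2$. Then $r_1>r_+$, the derivative $y_-'$ has the sign of $r-r_1$, and $y_+'$ has the sign of $r-r_2$. Moreover $r_1\le2$ if and only if $a\ge1/\sqrt2$.
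\end{lemma}

\begin{proof}
The sign of $y'_\pm$ is that of $D_\pm=2\De\mp2a\sqrt\De-r(r-1)$. Both $D_+$ and $D_-$ are negative at $r_+$ and positive for large $r$, and $D_+D_-=r(r(r-3)^2-4a^2)$. If $a>0$, then $D_->D_+$ for $r>r_+$, so $D_-$ vanishes only at $r_1$ and $D_+$ only at $r_2$. If $a=0$, both equal $r(r-3)$. Finally, $r(r-3)^2$ decreases on $[1,3]$ and equals $2$ at $r=2$.
\end{proof}

\begin{lemma}\label{lem:rays}
Let $r_+<R<r_1$. Consider a null geodesic of $g_0$, parametrized by $t$, with momentum $\xi(t)$ and $r_0<r(t_0)<R$. One of the following holds.
\begin{enumerate}
\item We have $r(t)<R$ for all $t\le t_0$, and $|\xi(t)|\to\infty$ as $t\to-\infty$.
\item The geodesic meets $r=R$ before $t_0$, and $dr/dt<0$ after the last such time.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{eq:kerr} we get
\begin{equation}\label{eq:K}
\big|K-|q|^2\xi_t\big|\le a\sin\theta\sqrt\Theta .
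\end{equation}
Suppose $dr/dt=0$ at a point with $r_+<r<r_1$. There $\Theta=K^2/\De$ and $K\ne0$, and $d^2r/dt^2$ has the sign of
\[
\pr_r\Big(\frac{K^2}{\De}\Big)=\frac{2K}{\De^2}\big(2r\De\xi_t-(r-1)K\big).
\]
By \eqref{eq:K}, $r^2|\xi_t|\le(1+a/\sqrt\De)|K|$. Since $D_-<0$, the displayed quantity is negative. Thus every critical point of $r$ in $(r_+,r_1)$ is a strict maximum. In $r\le r_+$ we have $dr/dt<0$, except along the generators of the horizon. This gives (2) when the geodesic meets $r=R$ in the past.

Otherwise $r(t)$ is monotone for $t\ll0$, so it converges as $t\to-\infty$. Modulo time translation and scaling of $\xi$, each limit orbit has constant $r\le R$, and is therefore a generator. On generators, $\xi$ is a multiple of $dr$ and $\frac{d}{dt}\log|\xi|$ is minus the surface gravity, which is positive. This gives (1).
\end{proof}

\subsection{Assumptions on the metric and choices of constants}

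Fix $0<\de\le1$.

\begin{assumption}\label{ass}
The metric $g$ is smooth on $\MM$, its components do not depend on $t$, and
\[
|g-g_0|+|\pr(g-g_0)|\le\ep\, r^{-1-\de}.
\]
\end{assumption}

For small $\ep$, the covector $dt$ is timelike and future causal curves leave $\MM$ through the spacelike boundary $r=r_0$. The Cauchy problem thus needs no boundary condition.

In Sections \ref{sec:basic}--\ref{sec:low}, apart from the statement of Theorem \ref{thm:grow}, we assume $a\le1/2$. We use radii
\[
2<R_1<R_2<R_3<r_1,
\]
where $R_3$ is given by Lemma \ref{lem:weights} and $R_1,R_2$ are then arbitrary. The constant $\ep$ is chosen last. In particular, $\pr_t$ is uniformly timelike on $r\ge R_1$. Implicit constants never depend on $\ep$ or on higher derivatives of $g$.

\subsection{Energy, Morawetz and flux quantities}

Let $\QQ_{\alpha\beta}[\psi]=\Re(\pr_\alpha\psi\pr_\beta\bar\psi)-\frac12g_{\alpha\beta}\,g^{-1}(d\psi,d\bar\psi)$, and let $\nabla$ be the gradient for $g$. Fix a smooth $\chi(r)$ with $\chi=0$ for $r\le R_1$, $\chi=1$ for $r\ge R_2$, and $\chi'>0$ in between. At each time, set
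\begin{gather*}
\M_{\rho,\rho'}[\psi]=\int_{\rho\le r\le\rho'}|\pr\psi|^2dx,\qquad \E[\psi]=\M_{r_0,\infty}[\psi],\qquad \N[F]=\int_\Sigma r^{1+\de}|F|^2dx,\\
\E_\chi[\psi]=\int_\Sigma\chi\,\QQ(\pr_t,-\nabla t)\sqrt{|g|}\,dx,\qquad 
\F[\psi]=\int_\Sigma\chi'\,\QQ(\pr_t,\nabla r)\sqrt{|g|}\,dx .
\end{gather*}
The inward flux $\F$ has no sign. We have
\begin{equation}\label{eq:coercive}
\M_{R_2,\infty}\les\E_\chi\les\E,\qquad |\F|\les\M_{R_1,R_2}.
\end{equation}
Given $\om\in\mathbb C$ and a function $u$ on $\Sigma$, we write $\pr u$, $\hBox_gu$, $\M_{\rho,\rho'}[u]$, $\E_\chi[u]$ and $\F[u]$ for the values at $t=0$ of $\pr\psi$, $\Box_g\psi$ and so on, with $\psi=e^{-i\om t}u$. Thus $|\pr u|^2=|\om|^2|u|^2+|\pr_xu|^2$. We always write $\eta=\Im\om$.

\section{Basic estimates for the wave equation}\label{sec:basic}

\subsection{Energy estimates}

\begin{lemma}\label{lem:energy}
There is $\eta_1>0$ such that solutions of \eqref{eq:wave} with data in $C_c^\infty(\Sigma)$ satisfy
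\begin{gather}
\E[\psi](t)\les\E[\psi](0)+\int_0^t\M_{r_0,R_2}[\psi]\,dt',\qquad \E[\psi](t)\les e^{\eta_1t}\E[\psi](0),\label{eq:Nenergy}\\
\frac{d}{dt}\E_\chi[\psi]=-\F[\psi].\label{eq:Tenergy}
\end{gather}
Also, fix $r_0<r_0'<r_0''<r_+$. For $0<\eta\le\eta_1$ and smooth $u$,
\begin{equation}\label{eq:interior}
\M_{r_0,r_0'}[u]\les\M_{r_0',r_0''}[u]+\int_{r\le r_0''}|\hBox_gu|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use the identity $\nabla^\alpha(\QQ_{\alpha\beta}X^\beta)=\Re(\Box_g\psi\,X\bar\psi)+\QQ_{\alpha\beta}\nabla^\alpha X^\beta$. For \eqref{eq:Nenergy}, take $X$ stationary, future timelike and equal to $\pr_t$ on $r\ge R_2$. The flux through $r=r_0$ has a good sign, and the second bound follows from the first by Gr\"onwall's lemma. For \eqref{eq:Tenergy}, take $X=\chi\pr_t$.

For \eqref{eq:interior}, take $X=\nabla r$, which is timelike on $r\le r_0''$, and integrate over the sphere of radius $r$ at $t=0$. The radial flux $e(r)$ is comparable to the integral of $|\pr u|^2$ over that sphere. Time derivatives of quadratic expressions produce a factor $2\eta$. Hence $|e'|\les e+\int_{\Sph}|\hBox_gu|^2$, and Gr\"onwall's lemma applies.
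\end{proof}

\subsection{Morawetz estimate near infinity}

\begin{lemma}\label{lem:far}
There are $R>4$ and a stationary metric $g^\flat$ on $\R^{1+3}$, equal to $g$ for $r\ge R$, such that solutions of $\Box_{g^\flat}\psi=0$ with compactly supported data satisfy
\[
\sup_{t\ge0}\|\pr\psi(t)\|_{L^2}^2+\int_0^\infty\!\!\int_{r\le2R}\big(|\pr\psi|^2+|\psi|^2\big)\les\|\pr\psi(0)\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Interpolate between the Minkowski metric and $g$ on $R/2\le r\le R$. The difference $h$ between $g^\flat$ and the Minkowski metric is supported in $r\ge R/2$, with $|h|\les r^{-1}$ and $|\pr h|\les r^{-1-\de}$. The Morawetz estimate of Metcalfe--Sogge \cite[Section 5]{MeSo} bounds
\[
\sup_t\|\pr\psi\|_{L^2}^2+\iint\langle r\rangle^{-1-\de/2}\big(|\pr\psi|^2+\langle r\rangle^{-2}|\psi|^2\big)
\]
by a constant times $\|\pr\psi(0)\|_{L^2}^2+\iint(|\pr h|+r^{-1}|h|)|\pr\psi|(|\pr\psi|+r^{-1}|\psi|)$. The last integral is absorbed when $R$ is large.
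\end{proof}

\subsection{The black box estimate in Kerr}

We use the following consequence of \cite{DRSR}. It is obtained from \cite[Lemma 8.1 and Section 3.4]{MS} by the Cauchy--Schwarz inequality. There is $r_\flat>r_+$ such that, for $F\in C_c^\infty(\MM)$, the forward solution of $\Box_{g_0}\psi=F$ satisfies
\begin{equation}\label{eq:DRSR}
\int_\MM\frac{|\psi|^2}{r^{3+\de}}+\int_{\MM\cap\{r\ge10\}}\frac{|\pr\psi|^2}{r^{1+\de}}\les\int_\MM r^{1+\de}|F|^2+\int_{\MM\cap\{r_\flat\le r\le10\}}|\pr F|^2 .
\end{equation}

\begin{lemma}\label{lem:blackbox}
Let $\eta>0$ and $|\om|\le\tau_0$. Let $u\in H^1(\Sigma)$ have compact support and be smooth near $\{r_\flat\le r\le10\}$, with $f=\hBox_{g_0}u\in L^2$. Then
\[
\int_\Sigma\frac{|u|^2}{r^{3+\de}}+\int_{r\ge10}\frac{|\pr u|^2}{r^{1+\de}}\les_{\tau_0}\N[f]+\|f\|^2_{H^1(r_\flat\le r\le10)} .
\]
\end{lemma}

\begin{proof}
Let $\beta(t)$ be smooth, equal to $1$ for $t\le0$ and to $0$ for $t\ge1$. Put $\psi_n=\beta(-t-n)e^{-i\om t}u$. By density, \eqref{eq:DRSR} applies to $F=\beta(t)\Box_{g_0}\psi_n$, whose forward solution equals $\psi_n$ for $t\le0$. Restrict the left side to $t\le0$ and let $n\to\infty$. The time integrals give a factor $1/(2\eta)$ on the left and at most $C(\tau_0)/\eta$ on the right.
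\end{proof}

\section{Statement of the main theorems and proof of boundedness}\label{sec:main}

\subsection{Statement of the main theorems}

\begin{theorem}[Boundedness, precise version]\label{thm:bdd}
Let $0\le a\le1/2$ and $0<\de\le1$. There are $\ep_0,C>0$ such that, if $g$ satisfies Assumption \ref{ass} with $\ep\le\ep_0$, then every solution of \eqref{eq:wave} with data in $C_c^\infty(\Sigma)$ satisfies
\begin{equation}\label{eq:main}
\sup_{t\ge0}\E[\psi](t)+\int_0^\infty\M_{r_0,R_2}[\psi]\,dt\le C\,\E[\psi](0).
\end{equation}
\end{theorem}

By density, the estimate extends to all data of finite energy.

\begin{theorem}[Growing modes, precise version]\label{thm:grow}
Let $1/\sqrt2\le a<1$, $0<\alpha<1$ and $\ep>0$. There are smooth stationary metrics $g_*$ and $g^{(m)}$, indexed by large integers $m$ and equal to $g_0$ for $|r-r_1|\ge\ep$, with the following properties.
\begin{enumerate}
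\item The metric $g_*$ is axisymmetric, and $\|g_*-g_0\|_{C^{1,\alpha}}<\ep$.
\item As $m\to\infty$, $g^{(m)}\to g_*$ in $C^k$ for every $k$.
\item The equation $\Box_{g^{(m)}}\psi=0$ has a nonzero solution $e^{-i\om t}u$ with $\Im\om>0$. Here $u\in C^\infty(\Sigma)$ decays exponentially with all its derivatives.
\end{enumerate}
\end{theorem}

Cutting off $u$ at a large radius and using finite speed of propagation, we see that no bound of the form \eqref{eq:main} holds on $g^{(m)}$.

\subsection{A global estimate in frequency space}

\begin{theorem}\label{thm:global}
Under the hypotheses of Theorem \ref{thm:bdd}, there are $A,C>0$ such that
\begin{equation}\label{eq:global}
\M_{r_0,R_2}[u]\le A\big(\F[u]+\eta\,\E_\chi[u]\big)+C\,\N[\hBox_gu]
\end{equation}
for all $u\in C_c^\infty(\Sigma)$ and all $\om$ with $0<\eta\le\eta_1$.
\end{theorem}

It is essential that $\F$ appears without an absolute value and that $A$ does not depend on $\om$. Theorem \ref{thm:global} is proved in Section \ref{sec:global}.

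\subsection{Proof of Theorem \ref{thm:bdd}}

Write $E_0=\E[\psi](0)$. Let $\eta_*$ be the infimum of those $\eta>0$ for which $\E[\psi](t)\le C_\eta e^{2\eta t}E_0$ holds for all solutions. By \eqref{eq:Nenergy}, $0\le\eta_*\le\eta_1/2$. Let $\eta_*<\eta\le\eta_1$.

\step1 \emph{Extension to the whole time axis.} Let $\chi^\flat(r)$ vanish for $r\le R$ and equal $1$ for $r\ge2R$. Let $\psi^\flat$ solve $\Box_{g^\flat}\psi^\flat=0$ with the data of $\psi$ multiplied by $\chi^\flat$. With $\beta$ as in the proof of Lemma \ref{lem:blackbox}, set
\[
\widetilde\psi=(1-\beta(t))(\psi-\chi^\flat\psi^\flat),
\]
extended by zero to $t\le0$. Then
\[
\Box_g\widetilde\psi=-[\Box_g,\beta](\psi-\chi^\flat\psi^\flat)-(1-\beta)[\Box_g,\chi^\flat]\psi^\flat .
\]
By finite speed of propagation, both terms are supported in a fixed bounded range of $r$. Lemmas \ref{lem:energy} and \ref{lem:far}, together with Hardy's inequality, give
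\begin{equation}\label{eq:source}
\int_\R\N[\Box_g\widetilde\psi]\,dt+\sup_{0\le t\le1}\E[\widetilde\psi]+\sup_{t\ge0}\E[\chi^\flat\psi^\flat]\les E_0 .
\end{equation}

\step2 \emph{A weighted Morawetz estimate.} Apply \eqref{eq:global} to $u=\int e^{i\om t}\beta(t-n)\widetilde\psi\,dt$, which lies in $C_c^\infty(\Sigma)$. Integrate in $\Re\om$ and use Plancherel's theorem. The terms produced by the cut-off near $t=n$ are bounded by a polynomial in $n$ times $e^{-2\eta n}(\E[\psi](n)+E_0)$. They vanish as $n\to\infty$, since $\eta>\eta_*$. We obtain
\[
\int_0^\infty e^{-2\eta t}\M_{r_0,R_2}[\widetilde\psi]\,dt\le A\int_0^\infty e^{-2\eta t}\big(\F[\widetilde\psi]+\eta\E_\chi[\widetilde\psi]\big)dt+CE_0 .
\]
For $t\ge1$, we have $\widetilde\psi=\psi$ on $r\le R_2$, and $\E_\chi[\widetilde\psi]\le2\E_\chi[\psi]+CE_0$ by \eqref{eq:source}. The interval $0\le t\le1$ contributes $O(E_0)$. Moreover, \eqref{eq:Tenergy} gives
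\[
\int_0^\infty e^{-2\eta t}\big(\F[\psi]+2\eta\E_\chi[\psi]\big)dt=\E_\chi[\psi](0).
\]
Therefore, with a constant independent of $\eta$,
\begin{equation}\label{eq:weighted}
\int_0^\infty e^{-2\eta t}\M_{r_0,R_2}[\psi]\,dt\les E_0 .
\end{equation}

\step3 \emph{Removal of the weight.} From \eqref{eq:Nenergy} and \eqref{eq:weighted}, $\int_0^\infty e^{-2\eta t}\E[\psi]\,dt\les\eta^{-1}E_0$. If $\eta_*>0$, this persists for $\eta=\eta_*$ by monotone convergence. Datko's theorem \cite{Dat} states that a strongly continuous semigroup on a Hilbert space with square integrable orbits decays exponentially in norm. Applied to $e^{-\eta_*t}$ times the wave evolution on the energy space, it contradicts the definition of $\eta_*$. Hence $\eta_*=0$. Letting $\eta\to0$ in \eqref{eq:weighted} and using \eqref{eq:Nenergy}, we obtain \eqref{eq:main}. \qed

\section{Proof of the global estimate}\label{sec:global}

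\subsection{Three intermediate estimates}

In the next three statements, $u\in C_c^\infty(\Sigma)$, $0<\eta\le\eta_1$ and $f=\hBox_gu$.

\begin{proposition}[Conditional estimate near the ergoregion]\label{prop:near}
For each $\varkappa>0$ there are $A_0\ge1$ and $C$ such that, for $\ep$ small enough,
\[
\M_{r_0,R_2}[u]\le A_0\F[u]+\varkappa\,\M_{r_0,R_3}[u]+C\int_{r\le R_3}\big(|f|^2+|u|^2\big).
\]
\end{proposition}

\begin{proposition}[High frequencies]\label{prop:high}
There are $\tau_1$ and $C_1$ such that, for $\ep$ small enough and $|\om|\ge\tau_1$,
\[
\M_{r_0,R_3}[u]\le C_1\big(\M_{r_0,R_2}[u]+\eta\,\E_\chi[u]+\N[f]\big).
\]
\end{proposition}

\begin{proposition}[Bounded frequencies]\label{prop:low}
For each $\tau_0$ there is $C$ such that, for $\ep$ small enough and $|\om|\le\tau_0$,
\[
\int_\Sigma r^{-1-\de}\big(|\pr u|^2+r^{-2}|u|^2\big)\le C\,\N[f].
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:global}}

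Apply Proposition \ref{prop:near} with $\varkappa=1/(4C_1)$. Choose $\tau_0\ge\tau_1$ such that $C\tau_0^{-2}\le\varkappa$. If $|\om|\ge\tau_0$, the term in $|u|^2$ is at most $\varkappa\M_{r_0,R_3}[u]$. Proposition \ref{prop:high} then gives
\[
\M_{r_0,R_2}[u]\le A_0\F[u]+\tfrac12\big(\M_{r_0,R_2}[u]+\eta\E_\chi[u]\big)+C\N[f].
\]
Since $\E_\chi\ge0$, we get \eqref{eq:global} with $A=2A_0$. If $|\om|\le\tau_0$, then Proposition \ref{prop:low} and \eqref{eq:coercive} bound $\M_{r_0,R_2}[u]+A|\F[u]|$ by $C\N[f]$. So \eqref{eq:global} holds with the same $A$. \qed

\section{Proof of Proposition \ref{prop:near}}\label{sec:near}

\subsection{A compactness lemma}

\begin{lemma}\label{lem:seq}
Let $g_n$ satisfy Assumption \ref{ass} with $\ep_n\to0$, and let $0<\Im\om_n\le\eta_1$. Let $u_n$ be smooth, with
\[
\M_{r_0,R_3}[u_n]\les1,\qquad \int_{r\le R_3}\big(|\hBox_{g_n}u_n|^2+|u_n|^2\big)\to0 .
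\]
Then $\liminf\F[u_n]\ge0$. If in addition $\F[u_n]\to0$, then $\M_{r_0,R_2}[u_n]\to0$.
\end{lemma}

\begin{proof}
We may pass to subsequences freely, and assume $\Im\om_n\to\eta\ge0$.

\step1 \emph{The defect measure.} On $\mathcal O=\R\times\{r_0<r<R_3\}$, the functions $\psi_n=e^{-i\om_nt}u_n$ are bounded in $H^1_{loc}$ and tend to $0$ in $L^2_{loc}$. By \cite{Ge,Ta}, there is a Radon measure $\mathfrak m\ge0$ on $\mathcal O\times\{|\xi|=1\}$ such that $\langle B\psi_n,\psi_n\rangle\to\int b\,d\mathfrak m$ whenever $B$ is a classical pseudodifferential operator of order $2$, with compactly supported kernel and principal symbol $b$. The slab $0\le t\le1$ has finite mass. Since $\psi_n(t+s)=e^{-i\om_ns}\psi_n(t)$, translating a set by $s$ in time multiplies its mass by $e^{2\eta s}$.

Write $L_n=\sqrt{|g_n|}\,\Box_{g_n}=L+\pr_\alpha k_n^{\alpha\beta}\pr_\beta$, where $L=\sqrt{|g_0|}\,\Box_{g_0}$ and $k_n\to0$ in $C^1$. Then $L\psi_n\to0$ in $H^{-1}_{loc}$. Hence $\mathfrak m$ is supported where $p:=\sqrt{|g_0|}\,g_0^{-1}(\xi,\xi)$ vanishes.

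\step2 \emph{Propagation.} Let $B$ now have order $1$. Since $L_n$ is symmetric and $L_n\psi_n\to0$ in $L^2_{loc}$, we have $\langle[L_n,B]\psi_n,\psi_n\rangle\to0$. Next,
\[
[\pr k_n\pr,B]=\pr[k_n,B]\pr+[\pr,B]k_n\pr+\pr k_n[\pr,B].
\]
Calder\'on's commutator estimate $\|[k,B]\|_{L^2\to L^2}\les\|k\|_{C^1}$, see \cite{CM}, shows that this operator tends to $0$ in norm from $H^1$ to $H^{-1}$. It follows that $\int H_pb\,d\mathfrak m=0$ for every $b$ which is homogeneous of degree $1$ in $\xi$ and compactly supported in $\mathcal O$.

On $p=0$ we have $H_pt\neq0$. Let $\gamma_s$ be the flow of $H_p/H_pt$, and let $\nu=|H_pt|\mathfrak m$. On each half of the light cone, the last identity says that $\int b\circ\gamma_s\,d\nu$ is independent of $s$. Hence
\begin{equation}\label{eq:transport}
\nu(\gamma_s\mathcal K)=\int_{\mathcal K}|\xi(s)|\,d\nu
\end{equation}
for every Borel set $\mathcal K\subset\{p=0,|\xi|=1\}$ whose orbits stay over $\mathcal O$ between times $0$ and $s$. Here $\xi(s)$ is the momentum after time $s$, and $\gamma_s\mathcal K$ is rescaled to $|\xi|=1$.

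\step3 \emph{The redshift.} Let $\mathcal K$ consist of the points with $0\le t\le1$ which satisfy alternative (1) of Lemma \ref{lem:rays}, with $R=R_3$. As $s\to-\infty$, the left side of \eqref{eq:transport} stays bounded, because $\eta\ge0$. The integrand on the right tends to infinity. Fatou's lemma gives $\nu(\mathcal K)=0$. Thus $\mathfrak m$ is carried by the points satisfying alternative (2), where $dr/dt<0$.

\step4 \emph{The flux.} For $0\le\varsigma\in C_c^\infty(\R)$,
\[
\F[u_n]\int\varsigma\, e^{2t\Im\om_n}dt\ \longrightarrow\ \int\varsigma(t)\chi'(r)\sqrt{|g_0|}\;\xi_t\,g_0^{-1}(dr,\xi)\,d\mathfrak m .
\]
On the support of $\chi'$, the field $\pr_t$ is timelike. So $\xi_t\,g_0^{-1}(dr,\xi)>0$ at null covectors with $dr/dt<0$, and the first claim follows.

If $\F[u_n]\to0$, then $\mathfrak m$ vanishes on $R_1<r<R_2$. Every orbit satisfying alternative (2) and meeting $r\le R_2$ crosses this shell. By \eqref{eq:transport}, $\mathfrak m$ vanishes on $r_0<r\le R_2$. Hence $\M_{r_0',R_2}[u_n]\to0$, and \eqref{eq:interior} covers the remaining layer.
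\end{proof}

\subsection{End of the proof of Proposition \ref{prop:near}}

Write $\mathbf L=\int_{r\le R_3}(|f|^2+|u|^2)$. First, there is $A_0\ge1$ such that, for small $\ep$,
\[
\M_{r_0,R_2}[u]\le A_0\big(|\F[u]|+\mathbf L\big)+\frac\varkappa2\M_{r_0,R_3}[u].
\]
Otherwise, take counterexamples with $A_0=n$ and $\ep\le1/n$, normalized by $\M_{r_0,R_3}=1$. They satisfy $|\F|+\mathbf L\to0$ and $\M_{r_0,R_2}\ge\varkappa/2$, against the second claim of Lemma \ref{lem:seq}. In the same way, the first claim and \eqref{eq:coercive} give $C$ such that, for small $\ep$,
\[
-\F[u]\le\frac{\varkappa}{4A_0}\M_{r_0,R_3}[u]+C\mathbf L .
\]
The proposition follows by writing $|\F|=\F+2\max(-\F,0)$. \qed

\section{Proof of Proposition \ref{prop:high}}\label{sec:high}

\subsection{A pseudoconvexity criterion}

To a function $\Phi(r)$ we associate, in Kerr,
\[
S=(\Phi')^2g_0^{-1}(dr,dr),\qquad p_\Phi=g_0^{-1}(\xi,\xi)-S\xi_t^2,\qquad
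\mathfrak h=\nabla^2r(\xi,\xi)+\tfrac12g_0^{-1}(dr,dS)\,\xi_t^2 .
\]
Note that $H_{p_\Phi}r=2g_0^{-1}(dr,\xi)$ and $H^2_{p_\Phi}r=4\mathfrak h$.

\begin{lemma}\label{lem:pseudo}
Fix a sign. On an interval in $\{r>2\}$, let $b(r)\ge y_\pm(r)$ satisfy $\pm b'>0$. For the minus sign, assume also $ab\le2$. If $\De(\Phi')^2=s_\pm(r,b(r))$, then $\pm\mathfrak h(\xi)>0$ for all $\xi\ne0$ with $p_\Phi(\xi)=g_0^{-1}(dr,\xi)=0$.
\end{lemma}

\begin{proof}
Put $s=\De(\Phi')^2$. In Boyer--Lindquist coordinates,
\[
|q|^2p_\Phi=\De\xi_r^2-K^2/\De+\Theta-s\xi_t^2,
\]
and $\xi_r=0$ at the covectors in question. There $\xi_t\ne0$, because $\pr_t$ is timelike. Let $P=K/\xi_t$, $\vartheta=\sqrt\Theta/|\xi_t|$ and $P_b=r^2\pm ab$. Then
\begin{equation}\label{eq:constraint}
\vartheta^2-P^2/\De=s=b^2-P_b^2/\De .
\end{equation}
By \eqref{eq:K}, we have $P\ge r^2-a\vartheta$. If $\vartheta\ge2a$, we also have $P\le r^2+a\vartheta$. The sign of $\mathfrak h$ is that of
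\begin{equation}\label{eq:G}
\xi_t^{-2}\pr_r\Big(\frac{K^2}{\De}\Big)+s'=\frac{2}{\De^2}(P-P_b)\big(2r\De-(r-1)(P+P_b)\big)+b'\,\pr_ys_\pm(r,b).
\end{equation}
By \eqref{eq:smono}, the last term has the required strict sign. It remains to see that the other term does not have the opposite sign.

Consider the minus sign. Suppose $P<P_b$. Then $a>0$ and $\vartheta\ge\tilde b:=(r^2-P)/a>b$. By \eqref{eq:constraint}, $s\ge s_-(r,\tilde b)>s_-(r,b)$, which is absurd. So $P\ge P_b\ge r^2-2\ge r(r-1)$. Since $(r-1)^2\ge\De$, the first term in \eqref{eq:G} is nonpositive.

Consider the plus sign, for which $b>r>2a$. If $\vartheta>b$, then $|P|\le r^2+a\vartheta$ and $s\ge s_+(r,\vartheta)>s_+(r,b)$, again absurd. So $\vartheta\le b$. Then \eqref{eq:constraint} gives $P\le P_b$, and $P+P_b\ge2r^2$. Since $r(r-1)\ge\De$, the first term in \eqref{eq:G} is nonnegative.
\end{proof}

\subsection{Construction of the weights}

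\begin{lemma}\label{lem:weights}
Let $a\le1/2$. There are $R_3\in(2,r_1)$, $d>0$ with $R_3<3-3d$, and smooth functions $\Phi_-$ on $(2,3+3d]$ and $\Phi_+$ on $[3-3d,\infty)$, such that:
\begin{enumerate}
\item the conclusion of Lemma \ref{lem:pseudo} holds for $\Phi_\pm$;
\item $\pm\Phi'_\pm\ge0$, with strict inequality on $[3-3d,3+3d]$, and $(\Phi_\pm'')^2\les|\Phi_\pm'|$;
\item $\Phi_-=0$ for $r\le R_3$, and $\Phi_+$ is constant for large $r$;
\item $\Phi_+(3)=\Phi_-(3)$ and $\Phi_\pm\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 \emph{The inner weight.} As $r\downarrow2$, $y_-(r)$ increases to $2/a\in(0,\infty]$. We have $y_-(3)<2/a$, since this is equivalent to $45a^2<12$. Take $R_3$ close to $2$. By Lemma \ref{lem:y}, $y_-(R_3)>y_-(r)$ on $(R_3,3+3d]$ for small $d$. We can therefore choose a smooth $b_-$ with $b_-'<0$ which equals $y_-$ on $(2,R_3]$, equals $y_-+e^{-1/(r-R_3)}$ just to the right of $R_3$, and on $(R_3,3+3d]$ lies above $y_-$ and as close as we like to the constant $y_-(R_3)$. Set
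\[
\Phi_-'=-\big(s_-(r,b_-)/\De\big)^{1/2},\qquad \Phi_-(R_3)=0 .
\]
We have $\De\,s_-(r,2/a)=r(r-2)(4a^{-2}-r(r+2))$. Let $R_3\downarrow2$ and $b_--y_-(R_3)\to0$ on $[R_3,3]$. Fatou's lemma and monotonicity in $a$ give
\[
\liminf|\Phi_-(3)|\ge\int_2^3 j(r)\,dr,\qquad j(r)=\frac{\sqrt{r(r-2)}}{r(r-2)+\frac14}\sqrt{16-r(r+2)} .
\]
For $a=0$ the left side is infinite. On $[2.12,3]$ we have $r(r-2)>\frac14$, so both factors of $j$ decrease. Also $j(2.4)>1.88$, $j(2.7)>1.16$ and $j(3)>0.53$. The integral thus exceeds
\[
0.28\cdot1.88+0.3\cdot1.16+0.3\cdot0.53>1 .
\]
We fix $R_3$ and $b_-$ so that $\Phi_-(3)<-1$.

\step2 \emph{The outer weight.} Take $y$ slightly larger than $y_+(3)$, and let $R_4>r_2$ solve $y_+(R_4)=y$. After decreasing $d$, we have $y_+<y$ on $[3-3d,R_4)$. Choose a smooth $b_+$ with $b_+'>0$ which equals $y_+$ for $r\ge R_4$, equals $y_++e^{-1/(R_4-r)}$ just to the left of $R_4$, and lies strictly between $y_+$ and $y$ on $[3-3d,R_4)$. Set
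\[
\Phi_+'=\big(s_+(r,b_+)/\De\big)^{1/2},\qquad\Phi_+(3)=\Phi_-(3).
\]
Since $y_+(3)=3(\sqrt{3+a^2}+a)$, we have
\[
\De\,s_+(r,y_+(3))=r(r-3)(c-r^2-3r),\qquad c=\tfrac23y_+(3)^2<32 .
\]
Use $c-r^2-3r\le(4.36-r)(r+7.36)$, $\De\ge r(r-2)$ and \eqref{eq:smono}. As $y\downarrow y_+(3)$, we get
\[
\limsup\int_3^\infty\Phi_+'\,dr\le\int_3^{4.36}\sqrt{(r-3)(4.36-r)}\;\frac{\sqrt{1+7.36/r}}{r-2}\,dr .
\]
The last factor is convex. It is less than $1.86$ at $r=3$ and less than $0.70$ at $r=4.36$. Bounding it by its chord, the integral is at most $\frac\pi8(1.36)^2\cdot1.28<1$. So $y$ can be fixed with $\Phi_+\le\Phi_-(3)+1<0$.

This proves (4). Property (1) is Lemma \ref{lem:pseudo}, and (2) and (3) follow from the explicit form of $b_\pm$ near $R_3$ and $R_4$.
\end{proof}

\subsection{The Carleman estimate}

Let $I_-=[R_1,3+3d]$, $I_+=[3-3d,\infty)$ and $\tau=|\om|$.

\begin{lemma}\label{lem:carleman}
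Let $\ep$ be small, $\tau$ large and $\eta>0$. If $u\in C_c^\infty(\Sigma)$ is supported in $\{r\in I_\pm\}$, then
\[
\int r^{-1-\de/2}e^{2\tau\Phi_\pm}|\pr u|^2\les\int r^{1+\de/2}e^{2\tau\Phi_\pm}|\hBox_gu|^2+\eta\int e^{2\tau\Phi_\pm}|\pr u|^2 .
\]
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_\pm$.

\step1 \emph{Choice of the multiplier.} We claim that there are smooth functions $\Lambda(r)>0$ and $\ell(x)$ such that, on $\{r\in I_\pm\}$,
\begin{equation}\label{eq:positive}
\Lambda\,g_0^{-1}(dr,\xi)^2\pm\mathfrak h(\xi)+\ell\,p_\Phi(\xi)\gtrsim r^{-1-\de/2}|\xi|^2 .
\end{equation}
Finsler's lemma \cite{Fi} states that a quadratic form which is positive on the nonzero zeros of a second form becomes positive definite after adding a multiple of the second. At a given point, apply it on the hyperplane $g_0^{-1}(dr,\xi)=0$ to find $\ell$, and then take $\Lambda$ large. For large $r$ we have $S=0$ and $\mathfrak h=r^{-1}|\xi_{\rm ang}|^2+O(r^{-2})|\xi|^2$, where $\xi_{\rm ang}$ is the angular part of $\xi$. There we take $\Lambda=r^{-1-\de/2}$ and $\ell=-\Lambda/2$. Condition \eqref{eq:positive} is convex in $(\Lambda,\ell)$ and monotone in $\Lambda$, so a partition of unity proves the claim.

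Put $\mathsf f=\pm\exp(\pm\int_3^r\Lambda)$. Then $|\mathsf f|\simeq1$, $\mathsf f'=\Lambda|\mathsf f|$ and $\mathsf f\Phi'\ge0$. Let
\[
X=\mathsf f\,\nabla r,\qquad w=\tfrac12\dive_{g_0}X_0+|\mathsf f|\ell .
\]
Here $X$ is built with the gradient of $g$, and $X_0$ is its value for $g_0$. Thus $w$ does not depend on $g$, and $w=O(r^{-1})$, $\pr w=O(r^{-2})$.

\step2 \emph{The energy identity.} In this step, all operations refer to $g$, including the one defining $S$. Let $\psi=e^{-i\om t}u$, $v=e^{\tau\Phi}\psi$ and $Z=g^{-1}(dr,dv)$. Then $\tau|v|=|\pr_tv|$, $|\pr v|\simeq e^{\tau\Phi}|\pr\psi|$, and
\[
\Box_gv+\tau^2Sv=e^{\tau\Phi}\Box_g\psi+2\tau\Phi'Z+\tau(\Box_g\Phi)v .
\]
The current $J_\alpha=\QQ_{\alpha\beta}[v]X^\beta+w\Re(\bar v\pr_\alpha v)+\frac12\tau^2S|v|^2X_\alpha$ therefore satisfies
\begin{equation}\label{eq:divJ}
\begin{split}
\dive J={}&\Re\big(e^{\tau\Phi}\Box_g\psi\;\overline{(X+w)v}\big)+\mathcal B+2\tau\mathsf f\Phi'|Z|^2\\
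&+\tau(2w\Phi'+\mathsf f\,\Box_g\Phi)\Re(\bar vZ)+\tau w(\Box_g\Phi)|v|^2+\Re\big(\bar v\,g^{-1}(dw,dv)\big),
\end{split}
\end{equation}
where
\[
\mathcal B=\mathsf f'|Z|^2+\mathsf f\,\nabla^2r(dv,d\bar v)+\tfrac12(XS)|\pr_tv|^2+\big(w-\tfrac12\dive X\big)\big(g^{-1}(dv,d\bar v)-S|\pr_tv|^2\big).
\]
For $g=g_0$, $\mathcal B$ is $|\mathsf f|$ times the Hermitian extension of the form \eqref{eq:positive}. Its coefficients involve only $g$ and $\pr g$, and they change by $O(\ep r^{-1-\de})$. Hence $\mathcal B\gtrsim r^{-1-\de/2}|\pr v|^2$.

\step3 \emph{The error terms.} By Lemma \ref{lem:weights}, $(2w\Phi'+\mathsf f\Box_g\Phi)^2\les\mathsf f\Phi'$, and $\Phi'$ has bounded support. The second line of \eqref{eq:divJ} is thus bounded in modulus by
\[
\tau\mathsf f\Phi'|Z|^2+C\tau^{-1}r^{-2}|\pr v|^2,
\]
which is absorbed for large $\tau$. Integrate \eqref{eq:divJ} over $t=0$ against $\sqrt{|g|}\,dx$. The left side gives $2\eta\int J^t\sqrt{|g|}\,dx$, and $|J^t|\les|\pr v|^2$. The Cauchy--Schwarz inequality for the source term completes the proof.
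\end{proof}

\subsection{End of the proof of Proposition \ref{prop:high}}

Let $\zeta_\pm(r)$ be cut-offs supported in $I_\pm$, with $\zeta_-=1$ on $[R_2,3+2d]$ and $\zeta_+=1$ on $[3-2d,\infty)$. Apply Lemma \ref{lem:carleman} to $\zeta_\pm u$ and add the two estimates. For $\tau\ge1$, the commutators are $O(|\pr u|)$ on the supports of $\zeta_\pm'$.

For some $c>0$, we have $\Phi_-\le\Phi_+-c$ on $[3+2d,3+3d]$, where $\zeta_+=1$. Likewise $\Phi_+\le\Phi_--c$ on $[3-3d,3-2d]$, where $\zeta_-=1$. These two commutator terms are therefore absorbed for large $\tau$. Only the one on $[R_1,R_2]$ remains. Since $\Phi_\pm\le0$, and $\Phi_-=0$ for $r\le R_3$, we obtain
\[
\M_{R_2,R_3}[u]\les\M_{R_1,R_2}[u]+\N[f]+\eta\,\M_{R_1,\infty}[u].
\]
By \eqref{eq:coercive}, the last term is at most $\eta_1\M_{R_1,R_2}[u]+C\eta\E_\chi[u]$. \qed

\section{Proof of Proposition \ref{prop:low}}\label{sec:low}

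Suppose that the proposition fails. Then there are $g_n$ with $\ep_n\to0$, frequencies $\om_n\to\om$, and $u_n\in C_c^\infty(\Sigma)$, such that
\begin{equation}\label{eq:normalized}
\int_\Sigma r^{-1-\de}\big(|\pr u_n|^2+r^{-2}|u_n|^2\big)=1,\qquad\N[\hBox_{g_n}u_n]\to0 .
\end{equation}
Write $\mathcal P_n$ and $\mathcal P$ for $\hBox_{g_0}$ at the frequencies $\om_n$ and $\om$.

\step1 \emph{The perturbation as a source.} Along a subsequence, $u_n\to u$ weakly in $H^1$ and strongly in $L^2$ on bounded sets, and $\mathcal Pu=0$. On $r\ge R_1$, the operators $\hBox_{g_n}$ are uniformly elliptic, with uniformly Lipschitz principal coefficients. Apply the interior $H^2$ estimate on balls of fixed size to $u_n$ minus its mean. We find that $u_n\to u$ in $H^1_{loc}(r>R_1)$, and that $\int_{r\ge10}r^{-1-\de}|\pr_x^2u_n|^2\les1$. Assumption \ref{ass} then gives
\begin{equation}\label{eq:farsource}
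\int_{r\ge10}r^{1+\de}|\mathcal P_nu_n|^2\les\N[\hBox_{g_n}u_n]+\ep_n^2\to0 .
\end{equation}

\step2 \emph{The limit vanishes.} Let $\zeta(r)$ equal $1$ for $r\le11$ and $0$ for $r\ge12$. Set $\tilde u_n=\zeta u+(1-\zeta)u_n$. By Step 1,
\[
\mathcal P_n\tilde u_n=\zeta(\mathcal P_n-\mathcal P)u+[\mathcal P_n,\zeta](u-u_n)+(1-\zeta)\mathcal P_nu_n
\]
satisfies $\N[\mathcal P_n\tilde u_n]\to0$. Let $\Pi_m$ be the projection onto azimuthal number $m$, which commutes with the Kerr operators. In $r>r_+$, the function $\Pi_mu$ is annihilated by $|q|^2\mathcal P+a^2\De^{-1}(\pr_\phi^2+m^2)$. This operator is elliptic by \eqref{eq:kerr}, so $\Pi_mu$ is smooth there. Hence $\mathcal P_n\Pi_m\tilde u_n\to0$ in $H^1(r_\flat\le r\le10)$ as well. Lemma \ref{lem:blackbox} gives $\Pi_m\tilde u_n\to0$ in $L^2_{loc}$. As $m$ is arbitrary, $u=0$.

\step3 \emph{The contradiction.} Now $\tilde u_n=(1-\zeta)u_n$, and Lemma \ref{lem:blackbox} shows that the part $r\ge12$ of the integral in \eqref{eq:normalized} tends to $0$. So does the part $R_2\le r\le12$, by Step 1. Finally, $\QQ(\pr_t,\nabla r)=\Re(\pr_t\psi\,g^{-1}(dr,d\bar\psi))$, so $|\F[u_n]|\les\tau_0\|u_n\|_{L^2(r\le R_2)}\to0$. Lemma \ref{lem:seq} gives $\M_{r_0,R_2}[u_n]\to0$. This contradicts \eqref{eq:normalized}. \qed

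\section{Proof of Theorem \ref{thm:grow}}\label{sec:grow}

Let $1/\sqrt2\le a<1$, so that $r_+<r_1\le2$. In this section $(t,\phi)$ are the Boyer--Lindquist coordinates, $z=\cos\theta$, and divergences refer to the density $dt\,dr\,dz\,d\phi$. For this density, $\sqrt{|g_0|}=|q|^2$. In four dimensions, $\sqrt{|g|}\,g^{-1}$ determines $g$ smoothly. So any small symmetric tensor $k$, supported in a compact range of radii in $r>r_+$, defines a metric $g$ by
\begin{equation}\label{eq:density}
\sqrt{|g|}\,g^{-1}=|q|^2g_0^{-1}+k,\qquad \sqrt{|g|}\,\Box_g\psi=|q|^2\Box_{g_0}\psi+\dive(k\cdot d\psi).
\end{equation}
We call a family of functions indexed by $m$ \emph{tempered} if each $C^j$ norm grows at most polynomially in $m$. We call it \emph{negligible} if each $C^j$ norm is $O(m^{-N})$ for all $N$.

\subsection{An axisymmetric potential well}

Put
\[
\RR(r,y)=-\De\,s_-(r,y)=r^4-2ayr^2+y^2r(2-r),\qquad y_1=y_-(r_1).
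\]
By Lemma \ref{lem:y}, $r_1$ is a double root of $\RR(\cdot,y_1)$, and $y_1<y_-(r_+)=r_+^2/a$. Thus
\begin{equation}\label{eq:Rfacts}
\RR(r,y_1)=r(r+2r_1)(r-r_1)^2,\qquad \pr_y\RR(r_1,y_1)<0,\qquad ay_1<r_+^2 .
\end{equation}
Fix a smooth function $\mathsf w(s)$ which equals $s^2$ for $|s|\ge4$, is positive for $|s|>3$, has simple zeros at $\pm3$, and is negative on $(-3,3)$ except that $\mathsf w(-1)=0$. For small $d>0$, define $W(r)$ by
\[
\RR(r,y_1)+\De W=r(r+2r_1)\,d^2\,\mathsf w\Big(\frac{r-r_1}{d}\Big).
\]
Let $g_*$ correspond to $k=-W\pr_t\otimes\pr_t$. The function $W$ is supported in $|r-r_1|\le4d$, and $\|W\|_{C^{1,\alpha}}\les d^{1-\alpha}$. We fix $d$ so small that $4d<\min(\ep,r_1-r_+)$, that part (1) of the theorem holds, and that $\pr_y\RR(r,y_1)<0$ for $|r-r_1|\le2d$. The well sits at $r=r_1-d<2$.

The wave equation on $g_*$ separates. The function $e^{-i\om t+im\phi}S(z)R(r)$ is a solution if
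\begin{align}
\pr_z\big((1-z^2)\pr_zS\big)&=\Big(\frac{m^2}{1-z^2}-a^2\om^2z^2-\lambda\Big)S,\label{eq:angular}\\
\De\pr_r(\De\pr_rR)&=\Big(\De(\lambda-m^2)-\om^2\big(\RR(r,y)+\De W\big)\Big)R,\qquad y=\frac m\om-a .\label{eq:radial}
\end{align}

\subsection{The angular functions}

For real $\om$ with $a|\om|\le m$, let $\lambda_m$ be the lowest eigenvalue of \eqref{eq:angular}. It is simple. Its eigenfunction, normalized by $S_m(0)=1$, has the form $S_m=(1-z^2)^{m/2}\sigma_m$, with $\sigma_m$ smooth, even and positive on $[-1,1]$.

\begin{lemma}\label{lem:angular}
We have $m^2\le\lambda_m\le m(m+1)$, and $S_m$ is nonincreasing on $[0,1]$. The family $\log\sigma_m$ is tempered on $[-1,1]$. For a fixed integer $L\ge2$, the family
\[
Z_m=e^{i(L-1)m\phi}\,S_{Lm}/S_m
\]
is smooth and tempered on $\Sph$.
\end{lemma}

\begin{proof}
The potential $m^2/(1-z^2)-a^2\om^2z^2$ increases on $[0,1)$, starting from $m^2$. This gives the lower bound on $\lambda_m$, and comparison with $\om=0$ gives the upper bound.

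Suppose that a function vanishes at $0$ and $1$, and that its derivative is a positive function times an increasing one. Then it is nonpositive on $[0,1]$. By \eqref{eq:angular}, this applies to $(1-z^2)S_m'$ and to $(1-z^2)(S_{Lm}'S_m-S_m'S_{Lm})$. So $S_m$ is nonincreasing on $[0,1]$, and $|Z_m|\le1$.

Let $N_m(z)=\lambda_m-m(m+1)+a^2\om^2z^2$. Then $((1-z^2)^{m+1}\sigma_m')'=-(1-z^2)^mN_m\sigma_m$. For $0\le z\le1$, integration from $z$ to $1$ gives
\[
\sigma_m'(z)=\frac1{1+z}\int_0^1\rho^mN_m(z_s)\sigma_m(z_s)\,ds,\qquad z_s=1-s(1-z),\quad\rho=s\,\frac{1+z_s}{1+z}\le1 .
\]
The monotonicity of $S_m$ gives $\rho^m\sigma_m(z_s)\le\sigma_m(z)$. The $z$-derivatives of $\log\rho$ are bounded. Differentiating and arguing by induction, we get $|\sigma_m^{(j)}|\les m^{C_j}\sigma_m$. Hence $\log\sigma_m$ is tempered.

Finally, $Z_m=(\sin\theta\,e^{i\phi})^n\sigma_{Lm}/\sigma_m$ with $n=(L-1)m$. Its derivatives of order $j\le n$ are bounded by a power of $m$ times $(\sin\theta)^{n-j}\sigma_{Lm}/\sigma_m$. Where $\sin\theta\ge m^{-N}$, this last quantity is at most $m^{jN}$, because $|Z_m|\le1$. For $N$ large, $\sigma_{Lm}/\sigma_m$ varies by a bounded factor on the caps $\sin\theta\le m^{-N}$, so the bound extends to them.
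\end{proof}

\subsection{The radial functions}

Take $\lambda=\lambda_m$ in \eqref{eq:radial}. Let $v=(r^2+a^2)^{1/2}R$. In this subsection, a prime denotes $d/dr^*$, where $dr^*=(r^2+a^2)\De^{-1}dr$. The equation becomes
\begin{equation}\label{eq:schr}
v''+\om^2Qv=0,\qquad Q=\frac{\RR(r,y)+\De W}{(r^2+a^2)^2}+O(m^{-1})\qquad(\om\simeq m).
\end{equation}
By Lemma \ref{lem:angular}, the error term is $O(m^{-1})$ in every $C^j$ norm, as a function of $1/r\in[0,1/r_+]$. For real $\om$, the flux $J[R]=\Im(\bar vv')=\Im(\bar R\,\De\pr_rR)$ is constant.

Let $\Omega=a/(r_+^2+a^2)$. We use two standard solutions, see \cite{SR14,DRSR}.
\begin{itemize}
\item The solution $R_H$ has $v\sim c\,e^{-i(\om-m\Omega)r^*}$ as $r^*\to-\infty$. The corresponding wave extends smoothly across the horizon to $r\ge r_0$.
\item The solution $R_\infty$ has $v\sim c\,e^{i\om r^*}$ as $r^*\to\infty$. For $\Im\om>0$, it decays exponentially with all its derivatives.
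\end{itemize}
For fixed $m$, the quantities $\lambda_m$, $\sigma_m$, $R_H$ and $R_\infty$ depend continuously on $\om$ in $\{\Im\om\ge0\}$ near a positive real value. The continuity holds with all derivatives, on $[-1,1]$ and on compact subsets of $(r_+,\infty)$.

If $\om$ is real and $y$ is near $y_1$, then $\om-m\Omega=\om(r_+^2-ay)/(r_+^2+a^2)\simeq m$ by \eqref{eq:Rfacts}. Hence
\begin{equation}\label{eq:signs}
J[R_H]<0<J[R_\infty].
\end{equation}

\begin{lemma}[The trapped wave]\label{lem:trapped}
There are real $\om_m$ with $m/\om_m-a\to y_1$, radii $\rho_m\to r_1-d$, and $c>0$ with the following property. At $\om=\om_m$ and for large $m$, the functions $v$ associated with $R_H$ and $R_\infty$ both satisfy $|v'(\rho_m)|\le e^{-cm}|v(\rho_m)|$.
\end{lemma}

\begin{proof}
\step1 \emph{A Dirichlet mode.} Consider the lowest Dirichlet eigenvalue of $-(d/dr^*)^2-\om^2Q$ on $|r-r_1|\le2d$. If $y$ is fixed slightly above $y_1$, then $Q<0$ there for large $m$, and the eigenvalue is positive. If $y$ is fixed slightly below $y_1$, then $Q\gtrsim1$ near $r_1-d$, and the eigenvalue is negative for large $m$. By continuity, it vanishes at some $\om_m$ with $m/\om_m-a\to y_1$.

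Let $D\ge0$ be the eigenfunction, with maximum $D(\rho_m)=1$. Within the interval, the set $\{Q\ge0\}$ contains $\rho_m$ and shrinks to $r_1-d$. On fixed neighborhoods of the endpoints, $D''\gtrsim m^2D$. Comparison with a hyperbolic sine gives, for some $c_0>0$,
\begin{equation}\label{eq:agmon}
|D'(r_1\pm2d)|\les e^{-c_0m}.
\end{equation}

\step2 \emph{Growth into the barrier.} Let $v$ correspond to $R_H$, and let $J=|J[R_H]|$. To the left of $r_1-2d$, the function $Q$ has a single zero $\rho_L$, close to $r_1-3d$. We have $-Q'\gtrsim1$ near $\rho_L$ and $Q\gtrsim1$ further left. The total variation of $Q$ is bounded.

The quantity $e=|v'|^2+\om^2Q|v|^2$ satisfies $e'=\om^2Q'|v|^2$, and $e\simeq mJ$ at the horizon. Hence $e\les mJ$ up to $\rho_L$. In particular, $|v'|^2\les mJ$ up to $\rho_L$, and $|v|^2\les J$ at distance $m^{-1/2}$ to the left of $\rho_L$. It follows that $|v|^2\les J$ and $|(|v|^2)'|\les m^{1/2}J$ at $\rho_L$. Where $Q\le0$,
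\[
(|v|^2)''=2|v'|^2+2\om^2|Q||v|^2\ge4\om|Q|^{1/2}J .
\]
So $(|v|^2)'>0$ at $r_1-2d$ for large $m$, and $|v|$ keeps increasing until $Q$ vanishes again. That happens at distance $o(1)$ from $\rho_m$. Gr\"onwall's lemma gives
\[
|v(r_1-2d)|\le e^{o(m)}\big(|v(\rho_m)|+|v'(\rho_m)|\big).
\]

\step3 \emph{Conclusion.} The Wronskian of $D$ and $v$ is constant, so $v'(\rho_m)=-D'(r_1-2d)\,v(r_1-2d)$. With \eqref{eq:agmon} and Step 2, this proves the claim for $R_H$. The proof for $R_\infty$ is the mirror image, starting from $r^*=+\infty$.
\end{proof}

We normalize $R_H$ and $R_\infty$ by $v(\rho_m)=1$, and let $I_m=[\rho_m-m^{-2},\rho_m+m^{-2}]$. By Lemma \ref{lem:trapped} and \eqref{eq:schr}, at $\om=\om_m$ and on $I_m$,
\begin{equation}\label{eq:match}
R_H,\ 1/R_H\ \text{are tempered},\qquad R_H-R_\infty,\ J[R_H],\ J[R_\infty]\ \text{are negligible}.
\end{equation}

\begin{lemma}[The superradiant wave]\label{lem:super}
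There is an integer $L\ge2$ with the following property. Let $\widetilde R$ be the horizon solution with azimuthal number $Lm$, eigenvalue $\lambda_{Lm}$ and $c=1$. At $\om=\om_m$, it is tempered on $I_m$, and $J[\widetilde R]\gtrsim m$.
\end{lemma}

\begin{proof}
The parameter $y$ now tends to $\tilde y=L(y_1+a)-a$. On $[r_+,r_1-d/2]$, the coefficient $r(2-r)$ of $y^2$ in $\RR$ is positive, because $r_1\le2$. For large $L$, we thus have $Q\gtrsim1$ on this interval, and $a\tilde y>r_+^2$. The energy $e$ of the previous proof then gives $|v|+m^{-1}|v'|\les1$ there. Also, $J[\widetilde R]=Lm\Omega-\om_m\gtrsim m$.
\end{proof}

This is the only place where $a\ge1/\sqrt2$ is used.

\subsection{End of the proof of Theorem \ref{thm:grow}}

\step1 \emph{The ansatz.} Define $\kappa_m>0$ by
\begin{equation}\label{eq:kappa}
\kappa_m^2\,\|S_{Lm}\|_{L^2}^2\,J[\widetilde R]=\|S_m\|_{L^2}^2\big(J[R_\infty]-J[R_H]\big)\qquad\text{at }\om=\om_m .
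\end{equation}
This is possible by \eqref{eq:signs} and Lemma \ref{lem:super}. By Lemma \ref{lem:angular}, $\|S_{Lm}\|_{L^2}$ is bounded below by a power of $m$. So $\kappa_m$ is negligible, by \eqref{eq:match}.

Let $\chi_m(r)$ be a tempered cut-off which goes from $1$ to $0$ within the middle half of $I_m$. For $0\le\kappa\le2\kappa_m$ and $\om=\om_m+i\eta$, with $\eta\ge0$ small depending on $m$, put
\[
u=R\,S_me^{im\phi}+\kappa\chi_m\widetilde R\,S_{Lm}e^{iLm\phi},\qquad R=\chi_mR_H+(1-\chi_m)R_\infty .
\]
Define $f$ by $\sqrt{|g_*|}\,\Box_{g_*}(e^{-i\om t}u)=e^{-i\om t}f$. It is supported in the interior of $I_m\times\Sph$. On $I_m\times\Sph$ we have $u=RS_me^{im\phi}(1+\zeta)$, where
\[
\zeta=\frac{\kappa\chi_m\widetilde RZ_m}{R},\qquad G:=\frac fu=\frac{[\pr_r\De\pr_r,\chi_m]\big(R_H-R_\infty+\kappa Z_m\widetilde R\big)}{R(1+\zeta)} .
\]
Both $\zeta$ and $G$ are smooth, including at the poles. For $\eta=0$ they are negligible, uniformly in $\kappa$.

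\step2 \emph{The equation for the metric.} We add to $k$ the tensor $\pr_t\otimes Y+Y\otimes\pr_t+U\pr_t\otimes\pr_t$. Here $Y$ is a real vector field and $U$ a real function on $I_m\times\Sph$. By \eqref{eq:density}, $e^{-i\om t}u$ solves the new wave equation exactly when
\begin{equation}\label{eq:YU}
\frac i\om\big(2Y\log u+\dive Y\big)+U=\frac G{\om^2}.
\end{equation}
The real part of \eqref{eq:YU} defines $U$ once $Y$ is known. The imaginary part reads
\begin{equation}\label{eq:divY}
\Xi^{-1}\dive(\Xi Y)=G_1,\qquad \Xi=\exp\Big(\frac{2\Re(\bar\om\log u)}{\om_m}\Big),\qquad G_1=\frac{|\om|^2}{\om_m}\Im\frac G{\om^2}.
\end{equation}
The weight $\Xi$ is multivalued in $\phi$, but its logarithmic differential is not. The factors $R$, $S_m$, $e^{im\phi}$ and $1+\zeta$ of $u$ give
\[
\Xi=\Xi_1(r)\,\Xi_2(z)\,e^{\varpi\phi}\,\Xi_3,\qquad\varpi=2\eta m/\om_m .
\]
The functions $\Xi_1$, $(1-z^2)^{-m}\Xi_2$ and $\Xi_3$ are smooth and positive. For $\eta=0$, we have $\Xi_1=|R|^2$, $\Xi_2=S_m^2$ and $\Xi_3=|1+\zeta|^2$.

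\step3 \emph{Solution of the divergence equation.} Decompose
\[
\Xi_3G_1=H_1(r)+H_2(r,z)+H_3,
\]
where $\int H_3\,d\phi=0$ and $\int H_2\,\Xi_2\,dz=0$. Then $Y=\Xi_3^{-1}(Y_1\pr_r+Y_2\pr_z+Y_3\pr_\phi)$ solves \eqref{eq:divY}, provided
\[
Y_1=\Xi_1^{-1}\int_{\min I_m}^r\Xi_1H_1,\qquad Y_2=\Xi_2^{-1}\int_{-1}^z\Xi_2H_2,\qquad(\pr_\phi+\varpi)Y_3=H_3 .
\]
We take $Y_3$ with zero mean in $\phi$. It is a convolution of $H_3$ over rotations about the axis, with a bounded kernel which is continuous in $\varpi$. So it is smooth, and bounded by $H_3$ in each $C^j$.

A smooth axisymmetric function on $\Sph$ is a smooth function of $z$, with $C^j$ norm bounded by its $C^{2j}$ norm on $\Sph$. This applies to $H_2$. For $z\le0$,
\[
\frac{Y_2}{1+z}=\int_0^1\frac{\Xi_2(z_s)}{\Xi_2(z)}H_2(r,z_s)\,ds,\qquad z_s=-1+s(1+z).
\]
The mean value condition gives the analogous formula for $z\ge0$. Hence $Y_2/(1-z^2)$ is smooth. It follows that $Y$, $Y\log u$ and $U$ are smooth on $I_m\times\Sph$.

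Let $\eta=0$. By Lemma \ref{lem:angular}, the ratio $\Xi_2(z_s)/\Xi_2(z)$ is at most $1$, and the $z$-derivatives of its logarithm are polynomially bounded. Therefore $Y$ and $U$ are negligible, uniformly in $\kappa$. For fixed $m$, they depend continuously on $(\eta,\kappa)$ in every $C^j$.

The functions $Y_2$ and $Y_3$ vanish near both ends of $I_m$. The same is true of $Y_1$, and hence of $Y$ and $U$, provided
\[
\mathfrak B(\eta,\kappa):=\int_{I_m\times\Sph}\Xi_1\Xi_2\Xi_3\,G_1\,dr\,dz\,d\phi=0 .
\]

\step4 \emph{The flux balance.} For $\eta=0$, the integrand is $\om_m^{-1}\Im(\bar uf)$. Green's formula and the orthogonality of distinct azimuthal modes give
\[
\mathfrak B(0,\kappa)=\frac{2\pi}{\om_m}\Big(\|S_m\|_{L^2}^2\big(J[R_\infty]-J[R_H]\big)-\kappa^2\|S_{Lm}\|_{L^2}^2J[\widetilde R]\Big).
\]
By \eqref{eq:kappa}, $\mathfrak B(0,0)>0>\mathfrak B(0,2\kappa_m)$. For each $m$, choose $\eta>0$ so small that both inequalities persist, and that $Y$ and $U$ differ from their values at $\eta=0$ by at most $e^{-m}$ in $C^m$, uniformly in $\kappa$. The intermediate value theorem gives $\kappa\in(0,2\kappa_m)$ with $\mathfrak B(\eta,\kappa)=0$.

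For these $\eta$ and $\kappa$, extend $Y$ and $U$ by zero, and let $g^{(m)}$ be the resulting metric. It is smooth and stationary, and $g^{(m)}\to g_*$ in every $C^k$. By \eqref{eq:YU}, $e^{-i\om t}u$ solves the wave equation on $g^{(m)}$, with $\Im\om=\eta>0$. To the left of $I_m$, it is a sum of two horizon solutions, so it extends smoothly to $\MM$. To the right of $I_m$, it is given by $R_\infty$, so it is nonzero and decays exponentially. This proves Theorem \ref{thm:grow}. \qed

\end{document}
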